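\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\proofend}{$\Box$\bigskip}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\Prob}{{\mathbf P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\eps}{\varepsilon}
\def\proof{\paragraph{Proof.}}

\begin{document}
\title{How long is a periodic trajectory\\ in the regular pentagon?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The billiard in a rational polygon unfolds to a family of linear flows on a translation surface. For a regular polygon, the affine symmetries of this surface form a lattice in $SL(2,\R)$. Veech deduced from this that the trajectories in a given direction are either all closed or all equidistributed \cite{Ve1,Ve2}.

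For the regular pentagon the closed directions are known: in a suitable coordinate, their slopes fill $\Q(\sqrt5)\cup\{\infty\}$ \cite{Le}. Davis, Fuchs and Tabachnikov \cite{DFT} arranged these directions in a tree and found a recursion that computes the periods along it; see \cite{DL,KZ} for later work on the set of periods. The recursion does not say how large the period is for a given slope. In the square, the slope $p/q$ gives a trajectory of length comparable to $\max(|p|,|q|)$. In the pentagon the answer is erratic: McMullen \cite{Mc3} exhibits slopes $s,4s,20s,6765s$ with lengths about $5$, $469$, $2338$ and $1.7\cdot10^{25}$. He proves that the length $L$ and the arithmetic height $H$ of the slope satisfy $\log L=O((\log H)^2)$, and that the exponent 2 cannot be lowered. We know of no earlier polynomial bound for $L$ that holds even for most slopes.

This paper determines the law behind these numbers. For a random slope of large height,
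$$L\approx H^{3/2}\exp\bigl(\sigma\sqrt{\log H}\cdot{\mathcal N}\bigr),$$
where $\sigma>0$ is a constant and ${\mathcal N}$ is a standard normal variable. We prove this in the form of a local limit theorem, for every Veech surface with quadratic trace field. In general, $3/2$ is replaced by $1/(1-\lambda)$, where $\lambda$ is a Lyapunov exponent.

There are two reasons to ask for such a theorem. First, reducing a slope by the Veech group is a non-arithmetic version of Euclid's algorithm, and the classical algorithm is Gaussian by the work of Hensley \cite{He} and of Baladi and Vall\'ee \cite{BV}. Secondly, the combinatorial type of a periodic direction need not be governed by congruences. McMullen \cite{Mc4} observes chaotic behavior experimentally, beginning with the regular 12-gon. We show that the types nevertheless have limiting frequencies and are asymptotically independent of the length. This applies to closed geodesics on the regular dodecahedron, one of the motivations of \cite{DFT}.

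Limit theorems for Lebesgue-almost every direction, such as \cite{AF}, do not give these results. There are about $T^2$ slopes of height at most $T$, so they can imitate a random direction only up to length $T$, while their trajectories close up at length $T^{3/2}$. The transfer operator method of \cite{BV} does not apply directly either, because the height involves the Galois conjugate of the Veech group, which is dense in $SL(2,\R)$.

We use a Lyons--Sullivan random walk \cite{LS,BL} on the Veech group. The modular embedding is holomorphic, so the conjugate walk also has Lebesgue measure as its stationary measure; this is a form of L\"owner's lemma on inner functions. As a result, the weights $H^{-2}$ are almost invariant under a Markov chain on the slopes. We analyze this chain by the spectral method of Le Page \cite{LP}, together with the local spectral gap of \cite{BY,BIS}. The resulting estimates hold only on average, and a lattice point count transfers them to the slopes, one range of heights at a time. A descent through ranges of heights of this kind appears in Tao's work on the Collatz map \cite{Ta}.

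\section{Statements of results}

\subsection{Directions and heights}

Let $X$ be a Veech surface whose trace field $K\subset\R$ is quadratic. Let $\cO$ be the ring of integers of $K$. A prime denotes Galois conjugation, applied entrywise to vectors and matrices. Choose linear coordinates in which the holonomy vectors of closed curves lie in $K^2$, and call $x=p/q$ the {\it slope} of the vector $(p,q)$. The periodic slopes are exactly the points of $\PP^1(K)$ \cite{Le,Ca,Mc2,Mc3}.

The {\it height} of $x=p/q$ is
$$H(x)=\frac{\max(|p|,|q|)\,\max(|p'|,|q'|)}{N(p\cO+q\cO)},$$
where $N$ is the norm of a fractional ideal. The number of slopes with $H(x)\le T$ is asymptotic to a positive multiple of $T^2$ \cite{Sc}. Let $\Prob_T$ be the uniform probability measure on these slopes. Let $L(x)$ be the length, in the original flat metric, of the shortest periodic trajectory of slope $x$.

There is a holomorphic or antiholomorphic map $f$ of the upper half-plane $\HH$ to itself, the {\it modular embedding}, such that $f(gz)=g'f(z)$ for all $g$ in the Veech group \cite{CW,Mc1,Mo}. It is neither constant nor an isometry. Let $\lambda$ be the average of $\|Df\|^2$, computed in the hyperbolic metrics, over the quotient of $\HH$ by the Veech group. By the Schwarz lemma, $0<\lambda<1$. Put
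$$\kappa=\frac1{1-\lambda}.$$
The number $\lambda$ is the Lyapunov exponent of the Galois conjugate of the tautological plane. For the billiard in a regular $n$-gon, $K$ is quadratic when $n=5,8,10,12$. In these cases $\lambda$ is a ratio of areas of two hyperbolic triangles \cite{CW,BM}:
$$\begin{array}{|c|c|c|c|c|}\hline
n&5&8&10&12\\ \hline
\lambda&1/3&1/3&1/2&1/5\\ \hline
\kappa&3/2&3/2&2&5/4\\ \hline\end{array}$$

\subsection{Lengths and periods}

The first result says that $L=H^{\kappa+o(1)}$ for almost all slopes.

\begin{theorem}\label{dev}
There are $c,C>0$ such that, for all $T\ge3$ and $s\ge0$,
$$\Prob_T\bigl(|\log L-\kappa\log H|>s\bigr)\le C(\log T)^C\exp\Bigl(-c\min\Bigl(\sqrt s,\frac{s^2}{\log T}\Bigr)\Bigr).$$
\end{theorem}

The second describes the fluctuations down to bounded factors in $L$.

\begin{theorem}\label{llt}
There is $\sigma>0$ such that, for every bounded interval $I$,
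$$\sqrt{\log T}\ \Prob_T\bigl(\log L-\kappa\log T\in s+I\bigr)=\frac{|I|}{\sigma\sqrt{2\pi}}\exp\Bigl(-\frac{s^2}{2\sigma^2\log T}\Bigr)+o(1)$$
as $T\to\infty$, uniformly in $s\in\R$. In particular, $(\log L-\kappa\log T)/\sqrt{\log T}$ converges in distribution to the centered normal law of variance $\sigma^2$.
\end{theorem}

The lengths and the combinatorial periods of all periodic trajectories of slope $x$ are within a bounded factor of $L(x)$. Hence Theorem \ref{dev} and the last assertion of Theorem \ref{llt} hold for them too. In particular, they hold with $\kappa=3/2$ for the periods computed in \cite{DFT}.

\subsection{Types of directions}

\begin{theorem}\label{types}
Let $\cC\subset\PP^1(K)$ be an orbit of a subgroup of finite index in the Veech group. Then:\\
(i) the density $d(\cC)=\lim_{T\to\infty}\Prob_T(\cC)$ exists;\\
(ii) the asymptotic formula of Theorem \ref{llt} remains true if one adds the condition $x\in\cC$ on the left and multiplies the main term by $d(\cC)$;\\
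(iii) if an element of $GL(2,\cO)$ maps $\cC$ onto another such orbit, the two orbits have the same density.
\end{theorem}

No congruence property of the subgroup is assumed. For example, the Veech group of the regular 12-gon with opposite sides glued is generated, in a suitable coordinate, by $x\mapsto x+\mu$ and $x\mapsto x/(1-x)$, where $\mu=2+\sqrt3$. It has two orbits of periodic slopes, which are exchanged by $x\mapsto-\mu/x$. Since $\mu$ is a unit, each has density $1/2$.

For the double pentagon, take the coordinate in which the Veech group is the Hecke group $G_5$, generated by $x\mapsto x+(1+\sqrt5)/2$ and $x\mapsto-1/x$.

\begin{corollary}\label{dod}
A cusp of a subgroup of index $n$ in $G_5$, whose width is $k$ times that of the cusp of $G_5$, accounts for a set of slopes of density $k/n$.
\end{corollary}

The unfolded regular dodecahedron has a Veech group of index 2106 in $G_5$, with 362 cusps \cite{AAH}. Thus each of its 362 types of closed geodesic directions has density $k/2106$, where $k$ is its relative width. Within each type the lengths are log-normal around $H^{3/2}$.

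\section{Proofs}

The letters $c,C$ denote positive constants that may change from line to line.

\subsection{A random walk on the Veech group}

The Veech group preserves a lattice in $K^2$, so it has a torsion-free subgroup $\Gamma\subset SL(2,\cO)$ of finite index. We take $\Gamma$ inside the subgroup given in Theorem \ref{types}. It has finitely many orbits on $\PP^1(K)$.

A point $z\in\HH$ defines a Euclidean norm $|(p,q)|_z=|p-zq|/\sqrt{{\rm Im}\,z}$, and $|gv|_{gz}=|v|_z$. Fix $z_0\in\HH$. We use the norm at $z_0$ on the plane where $\Gamma$ acts and the norm at $f(z_0)$ on the plane where $\Gamma'$ acts, and write $|\cdot|$ for both. Then $2\log\|g\|$ is the distance from $z_0$ to $gz_0$, so $\|g'\|\le\|g\|$ by the Schwarz lemma.

Let $S=\PP^1(\R)$. Directions in the two planes are denoted by $x,\xi\in S$, and $v,w$ are always unit vectors in these directions. Let $dx,d\xi$ be the angular measures of mass one, and put $d(x,\tilde x)=|\det(v,\tilde v)|$. The Jacobian of $g$ at $x$ is $|gv|^{-2}$, and
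\begin{equation}\label{dist}
d(gx,g\tilde x)=\frac{d(x,\tilde x)}{|gv|\,|g\tilde v|}.
\end{equation}

For a slope $x\in\PP^1(K)$, let $v_x=(p,q)\in K^2$ be the holonomy of the shortest periodic trajectory of that slope. Then $v_{gx}=\pm gv_x$. Put
$$h(x)=\log\frac{|v_x|\,|v_x'|}{N(p\cO+q\cO)},\qquad D(x)=\log|v_x|-\kappa h(x).$$
The differences $h-\log H$ and $\log|v_x|-\log L$ are continuous functions of $(x,x')\in S\times S$. For $g\in\Gamma$ and $(x,\xi)\in S\times S$, define
$$\Delta h=\log|gv|+\log|g'w|,\qquad \Delta D=\log|gv|-\kappa\,\Delta h.$$
When $x\in\PP^1(K)$ and $\xi=x'$, these are the increments of $h$ and $D$ from $x$ to $gx$.

McMullen's bound \cite{Mc3} gives
\begin{equation}\label{mcm}
|D(x)|\le C(1+|h(x)|)^2.
\end{equation}
(Along the geodesic from $z_0$ to $x$, the height computed with the norms at $z$ and $f(z)$ is non-increasing, and it drops at a definite rate over compact parts of $\Gamma\backslash\HH$. So there are $O(1+|h|)$ cusp excursions before the last one, and Liouville's inequality bounds the length of each by $O(1+|h|)$.)

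\begin{lemma}\label{walk}
There is a symmetric probability measure $\nu$ on $\Gamma$, positive on every element, such that:\\
(i) $\sum\nu(g)\|g\|^\beta<\infty$ for some $\beta>0$;\\
(ii) $\sum\nu(g)|gv|^{-2}\le1$ and $\sum\nu(g)|g'w|^{-2}\le1$ for all $x$ and $\xi$, with equality almost everywhere;\\
(iii) the numbers $\ell=\sum\nu(g)\int\log|gv|\,dx$ and $\ell'=\sum\nu(g)\int\log|g'w|\,d\xi$ satisfy $\ell'=\lambda\ell>0$.
\end{lemma}

\proof
We use the Lyons--Sullivan discretization of Brownian motion \cite{LS}, in the symmetric form of Ballmann and Ledrappier \cite{BL}. Surround each point of $\Gamma z_0$ by two small concentric discs. A trial consists of running Brownian motion until it hits an inner disc and then leaves the corresponding outer one. Each trial is accepted with probability bounded below. The centers at the accepted trials form a random walk on $\Gamma$. Its law $\nu$ is symmetric and everywhere positive, and
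$$F(z_0)=\sum\nu(g)F(gz_0)$$
for every bounded harmonic function $F$.

In $\Gamma\backslash\HH$, each trial starts in a fixed compact set, and the complement of a disc has a positive lowest Dirichlet eigenvalue. So the duration of a trial has an exponential tail, and so does the duration of a step of the walk. The probability that Brownian motion travels farther than $Ct$ within time $t\ge1$ is at most $e^{-t}$. This gives (i).

The function $z\mapsto|v|_z^{-2}$ is a Poisson kernel. For continuous $\chi$, the functions $\int\chi(x)|v|_z^{-2}dx$ and $\int\chi(\xi)|w|_{f(z)}^{-2}d\xi$ are therefore bounded and harmonic in $z$. The mean value property and the symmetry of $\nu$ give equality almost everywhere in (ii). Both sums are lower semicontinuous, so the inequalities hold everywhere.

Thus $dx$ and $d\xi$ are stationary measures. By Furstenberg's formula, $\ell$ and $\ell'$ are the Lyapunov exponents of the walk and of its conjugate. The image of Brownian motion $B_t$ under $f$ is Brownian motion run with the clock $\int_0^t\|Df(B_s)\|^2ds$. By the ergodic theorem this clock is asymptotic to $\lambda t$. Hence $f(B_t)$ escapes $\lambda$ times as fast as $B_t$, which proves (iii).
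\proofend

Norms of functions of $\xi$ are taken in $L^2(d\xi)$.

\begin{lemma}\label{poin}
The group $\Gamma'$ is dense in $SL(2,\R)$. There is a finite set $\Sigma\subset\Gamma$ such that, for $s\in\R$ and $F\in L^2(d\xi)$,
$$\sum_{g\in\Sigma}\bigl\|\,|g'w|^{is}F(g'\xi)-F(\xi)\bigr\|^2\ge
\begin{cases}c\,\|F-\int F\|^2,&s=0,\\ c(s)\|F\|^2,&s\ne0,\end{cases}$$
where $c(s)>0$.
\end{lemma}

\proof
The group $\Gamma'$ is Zariski dense, so it is dense or discrete. If it were discrete, $f$ would induce a non-constant map between two hyperbolic surfaces with isomorphic fundamental groups. This map would have finite degree and the surfaces would have equal areas, forcing $\lambda\ge1$.

Let $B\subset\R^2\setminus\{0\}$ be the annulus between the circles of radii 1 and 2. Since $\Gamma'$ is dense and has algebraic entries, the expansion theorem of \cite{BIS} for homogeneous spaces applies. It gives a finite set $\Sigma$ such that $B\cap\bigcup_{g\in\Sigma}g'A$ has area at least $(1+c)$ times that of $A$, whenever $A\subset B$ has at most half the area of $B$. By Cheeger's argument, the variance of any function $V$ on $B$ is at most
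$$C\sum_{g\in\Sigma}\int_{B\cap g'^{-1}B}|V\circ g'-V|^2.$$
Apply this to $V(rw)=r^{is}F(\xi)$. For $s\ne0$, the variance in $r$ alone is at least $c(s)\|F\|^2$.
\proofend

\subsection{Transfer operators}

Let $\nu_n$ be the $n$-th convolution power of $\nu$. Consider the Markov chain that moves from $(x,\xi)$ to $(gx,g'\xi)$ with probability $\nu(g)|g'w|^{-2}$. By Lemma \ref{walk}, it preserves $dx\,d\xi$. Jensen's inequality and a change of variable show that, for any functions $F_g\in L^2(d\xi)$,
\begin{equation}\label{jensen}
\Bigl\|\sum_g\nu(g)|g'w|^{-2}F_g(g'\xi)\Bigr\|^2\le\sum_g\nu(g)\|F_g\|^2.
\end{equation}

Fix $0<\alpha<\min(\beta,1)/10$. Let $\cB$ be the Banach space of $\alpha$-H\"older maps $x\mapsto F(x,\cdot)$ from $S$ to $L^2(d\xi)$. Its norm is the sum of the supremum norm $\|F\|_\infty$ and the H\"older seminorm $[F]$. Put $\Pi F=\iint F\,dx\,d\xi$. For $\theta=(t,\tau)$, define
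$$Q_\theta F(x,\xi)=\sum_g\nu(g)|g'w|^{-2}e^{it\Delta h+i\tau\Delta D}F(gx,g'\xi).$$
The exponential equals $|gv|^{i\theta_1}|g'w|^{i\theta_2}$, where $\theta_1=t+(1-\kappa)\tau$ and $\theta_2=t-\kappa\tau$. This change of variables is invertible.

\begin{proposition}\label{spec}
The operators $Q_\theta$ on $\cB$ depend analytically on $\theta$ in a complex neighborhood of $\R^2$. Moreover:\\
(i) on a compact subset of $\R^2\setminus\{0\}$, one has $\|Q_\theta^n\|\le Ce^{-cn}$;\\
(ii) near $0$, one has $Q_\theta^n=\Lambda(\theta)^n\Pi_\theta+O(e^{-cn})$, where $\Pi_\theta=\Pi+O(|\theta|)$ and
$$\log\Lambda(\theta)=ibt-q(\theta)/2+O(|\theta|^3).$$
Here $b=(1-\lambda)\ell>0$, and $q$ is a positive definite quadratic form.
\end{proposition}

\proof
The function $\log|gv|$ of $x$ has Lipschitz constant $O(\|g\|^2)$. By (\ref{dist}), (\ref{jensen}) and Lemma \ref{walk}(i), the series for $Q_\theta$ converges in operator norm, locally uniformly near $\R^2$. This gives analyticity.

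By the strict Jensen inequality and Lemma \ref{walk}(ii), $\sum\nu(g)|gv|^{-4\alpha}<1$ for every $x$. The sum is continuous in $x$, so it is at most some $\rho^2<1$. For real $\theta$, (\ref{dist}) and (\ref{jensen}) now give
\begin{equation}\label{ly}
\|Q_\theta F\|_\infty\le\|F\|_\infty,\qquad [Q_\theta F]\le\rho[F]+C|\theta_1|^\alpha\|F\|_\infty.
\end{equation}

{\it The operator $Q_0$.} If $F$ depends only on $\xi$, then $\|F\|^2-\|Q_0F\|^2$ is the integral over $\xi$ of the variance of $F(g'\xi)$, where $g$ is one step of the chain. The identity has positive probability, so this is at least $c\sum_{g\in\Sigma}\|F\circ g'-F\|^2$. By Lemma \ref{poin}, $Q_0$ strictly contracts the functions of $\xi$ with mean zero. For general $F$, (\ref{ly}) shows that $Q_0^nF$ is within $O(\rho^n)$ of a function of $\xi$ alone. Applying $Q_0^n$ once more, we obtain $\|Q_0^{2n}-\Pi\|\le Ce^{-cn}$.

{\it Proof of (i).} By continuity, it suffices to show that $Q_\theta$ has spectral radius less than 1 for each real $\theta\ne0$. By (\ref{ly}), the radius is at most 1. If it equals 1, there are $|z|=1$ and unit vectors $F_j\in\cB$ with $Q_\theta F_j-zF_j\to0$. By (\ref{ly}), $\|F_j\|_\infty$ stays away from zero. Passing to a subsequence, the functions $\|F_j(x)\|^2$ converge uniformly to a nonzero continuous function $N_0(x)$.

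By (\ref{jensen}), $N_0(x)\le\sum\nu(g)N_0(gx)$. The set where $N_0$ is maximal is therefore $\Gamma$-invariant, so $N_0$ is constant. Thus (\ref{jensen}) is asymptotically an equality, that is, the variance over one step tends to zero. Comparing the step $g$ with the identity, we get
\begin{equation}\label{almost}
|gv|^{i\theta_1}|g'w|^{i\theta_2}F_j(gx,g'\xi)-F_j(x,\xi)\to0\quad\mbox{in }L^2(d\xi)
\end{equation}
for all $g$ and $x$. Using this at two points $x,\tilde x$ gives
$$\limsup_j\Bigl\|F_j(x)-\Bigl(\frac{|gv|}{|g\tilde v|}\Bigr)^{i\theta_1}F_j(\tilde x)\Bigr\|\le\|g'\|\,d(gx,g\tilde x)^\alpha.$$

Since $\Gamma$ is discrete and $\Gamma'$ is not, there are $g_k\to\infty$ with $g_k'$ bounded. We may assume that $g_k/\|g_k\|$ converges to a matrix of rank one, with kernel $\omega\in S$. Taking $g=g_k$ and letting $k\to\infty$, we find for $x,\tilde x\ne\omega$ that
\begin{equation}\label{ratio}
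F_j(x)-\Bigl(\frac{d(x,\omega)}{d(\tilde x,\omega)}\Bigr)^{i\theta_1}F_j(\tilde x)\to0.
\end{equation}
Multiplying all $g_k$ on the right by a fixed element gives the same statement for another point $\tilde\omega\ne\omega$. Since $\|F_j(\tilde x)\|$ stays away from zero, the two scalar factors coincide. So the absolute value of the cross-ratio of $x,\tilde x,\omega,\tilde\omega$, raised to the power $i\theta_1$, is identically 1. This forces $\theta_1=0$, and hence $\theta_2\ne0$. Now (\ref{ratio}) says that $F_j$ is asymptotically independent of $x$, and (\ref{almost}) contradicts Lemma \ref{poin}.

{\it Proof of (ii).} The decomposition follows by analytic perturbation of the simple isolated eigenvalue 1 of $Q_0$. Let $\E$ denote expectation for the stationary chain. Then $\E\log|gv|=\ell$. The change of variable $\xi\mapsto g'\xi$ gives $\E\log|g'w|=-\ell'$. Hence $\E\Delta h=b$ and $\E\Delta D=\ell-\kappa b=0$, which gives the linear term.

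For real $\theta\ne0$, put $Z=t(\Delta h-b)+\tau\Delta D$. Let $F\in\cB$ be a real solution of $F-Q_0F=\E(Z\mid x,\xi)$. The second order perturbation formula reads
$$q(\theta)=\E\bigl(Z+F(gx,g'\xi)-F(x,\xi)\bigr)^2.$$
If this vanishes, the expression in parentheses vanishes almost everywhere for every $g$. Taking $g$ to be the identity gives $t=0$. Then $Q_\theta e^{iF}=e^{iF}$, contrary to (i).
\proofend

Let $\E_m$ denote expectation for $m$ steps of the stationary chain, with $\Delta h,\Delta D$ the total increments. Part (ii) at imaginary $\theta$ gives, for small real $y$,
\begin{equation}\label{chern}
\E_m e^{y(\Delta h-bm)}+\E_m e^{y\Delta D}\le Ce^{Cy^2m}.
\end{equation}

\subsection{From integrals to sums over slopes}

Give each slope $x\in\PP^1(K)$ the weight $M(x)=e^{-2h(x)}$, and write $M(F)=\sum M(x)F(x)$. A function $\Phi$ on $S\times S\times\R$ is evaluated on slopes as $\Phi(x,x',h(x))$. Its $L^1$ norm is taken with respect to $dx\,d\xi\,dh$.

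\begin{lemma}\label{sample}
The slopes with $h$ in a unit interval have total weight at most $C$. If $u\ge2$ and $\Phi$ has Lipschitz constant at most $e^{u/8}$ on $S\times S\times[u/2,2u]$, then
$$\sum_{u/2\le h(x)\le2u}M(x)|\Phi(x,x',h(x))|\le C\|\Phi\|_1+Cue^{-u/8},$$
where the norm is taken over this region.
\end{lemma}

\proof
Consider a cube in $S\times S\times\R$ at level $h$, with side $r\in[e^{-h/2},1]$. Each slope in it is spanned by a vector $a\in K^2$ whose coordinates generate one of a fixed finite set of ideals. Multiplying by a unit, we may assume that $|a|$ and $|a'|$ are both comparable to $e^{h/2}$.

The points $(a,a')$ lie in a fixed lattice in $\R^4$. The cube confines their two angles, and the logarithm of the product of their norms, to intervals of length $r$, for each choice of the ideal. The unit neighborhood of this set has volume $O(r^3e^{2h})$. So the cube has weight $O(r^3)$. Take $r=1$ for the first claim, and subdivide into cubes of side about $e^{-u/4}$ for the second.
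\proofend

Choose $A\ge\max(1,b)$ so large that the set $G_m=\{g:\|g\|\le e^{Am}\}$ has $\nu_m(G_m)\ge1-e^{-m}$ for all $m\ge1$. Put $\eps=1/(100A)$. For a function $F$ on slopes, define
$$P_mF(x)=\sum_{g\in G_m}\nu_m(g)|g'w|^{-2}F(gx),$$
where $w$ is the unit vector in the direction $x'$. By Lemma \ref{walk}(ii), $P_m1\le1$. If $m\le\eps u$, each $g\in G_m$ changes $h$ by at most $u/50$.

\begin{lemma}\label{inv}
Let $u$ be large and $m\le\eps u$. If $|F|\le1$ and $F$ is supported on $u/2\le h\le2u$, then $|M(F)-M(P_mF)|\le Cue^{-m}$.
\end{lemma}

\proof
We have $M(x)|g'w|^{-2}=M(gx)|gv|^2$. Summing over $gx$ instead of $x$ gives
$$M(P_mF)=M(kF),\qquad k(x)=\sum_{g\in G_m}\nu_m(g)|g^{-1}v|^{-2}.$$
By Lemma \ref{walk}(ii), $k\le1$. Also $\int(1-k)\,dx\le e^{-m}$, and $k$ has Lipschitz constant $O(e^{4Am})$. Apply Lemma \ref{sample} to $1-k$.
\proofend

\subsection{Large deviations}

We prove Theorem \ref{dev} in the following form: for $u\ge2$,
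\begin{equation}\label{tail}
M\{h\le u,\ |D|>s\}\le Cu^C\exp\bigl(-c\min(\sqrt s,\ s^2/u)\bigr).
\end{equation}
The theorem follows, since every slope of height at most $T$ has weight at least $cT^{-2}$. We may assume that $s$ is large.

Put $\eta=b\eps/4$ and $u_j=(1-\eta)^ju$. By (\ref{mcm}), there is $c_0>0$ such that $|D|\le s/2$ whenever $h\le c_0\sqrt s$. Let $J$ be the first index with $u_J\le c_0\sqrt s$. Set
$$\delta_j=\min\bigl(\eta u_j,\ c_1s(u_j/u)^{1/4}\bigr),\qquad s_j=s-\delta_0-\dots-\delta_{j-1},$$
where $c_1$ is so small that all $s_j\ge s/2$. Put $e_j=M\{h\le u_j,\ |D|>s_j\}$. Then $e_J=0$.

For $j<J$, let $m=\lfloor\eps u_j\rfloor$, and let $F$ be the indicator of the set $\{u_{j+1}<h\le u_j,\ |D|>s_j\}$. By Lemma \ref{inv},
$$e_j\le e_{j+1}+M(P_mF)+Cu_je^{-m}.$$
Suppose that $F(gx)=1$, and that both $|\Delta h-bm|$ and $|\Delta D|$ are at most $\delta_j$. Then $h(x)\le u_{j+1}$ and $|D(x)|>s_{j+1}$. Since $P_m1\le1$, such pairs $(x,g)$ contribute at most $e_{j+1}$ to $M(P_mF)$.

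The indicator of the remaining pairs is at most
$$e^{-y\delta_j}\sum_\pm\bigl(e^{\pm y(\Delta h-bm)}+e^{\pm y\Delta D}\bigr),\qquad y=c_2\delta_j/u_j,$$
with $c_2$ small. Sum this over $g\in G_m$ with the weights $\nu_m(g)|g'w|^{-2}$. The result is a function of $(x,\xi)$ with Lipschitz constant $O(e^{6Am})$. By (\ref{chern}), its integral is at most $C\exp(-c\delta_j^2/u_j)$. Lemma \ref{sample} therefore gives
$$e_j\le2e_{j+1}+Cu_j\exp(-c\delta_j^2/u_j).$$
Since $\delta_j^2/u_j\ge c\min(\sqrt s,s^2/u)$ and $J=O(\log u)$, we obtain (\ref{tail}).
\proofend

\subsection{The characteristic function of the length}

Fix an orbit $\cC$ of $\Gamma$, and put
$$S_\tau(\Phi)=\sum_{x\in\cC}M(x)e^{i\tau D(x)}\Phi(x,x',h(x)).$$
Call $\zeta$ {\it band-limited} if $\zeta(h)=\int\hat\zeta(t)e^{ith}dt$ with $\hat\zeta$ smooth and compactly supported. Let $\sigma^2=q(0,1)/b$.

\begin{proposition}\label{char}
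There is a constant $c_\cC\ge0$ with the following property. Let $\chi$ be smooth on $S\times S$, let $\zeta$ be band-limited, and put $\Phi_U=\chi(x,\xi)\zeta(h-U)$. Fix $\Theta>0$. As $U\to\infty$,
$$S_\tau(\Phi_U)=\begin{cases}
c_\cC\,\Pi\chi\,\bigl(\int\zeta\bigr)\,e^{-\sigma^2\tau^2U/2}+O(U^{-0.03}),&|\tau|\le U^{-1/2}\log U,\\
O(U^{-2}),&U^{-1/2}\log U\le|\tau|\le\Theta.\end{cases}$$
\end{proposition}

\proof
Throughout, $|\tau|\le\Theta$.

{\it Step 1: one range of heights.} Define
$$R_m\Phi(x,\xi,h)=\sum_g\nu_m(g)|g'w|^{-2}e^{i\tau\Delta D}\Phi(gx,g'\xi,h+\Delta h).$$
This operator does not increase $L^1$ norms, and
\begin{equation}\label{fourier}
R_m(\chi e^{ith})=e^{ith}Q_{(t,\tau)}^m\chi.
\end{equation}
Let $\Phi$ and $\Psi$ be supported in $0.6u\le h\le1.9u$, with bounded Lipschitz norms. We claim that, for $m\le\eps u$,
\begin{equation}\label{block}
|S_\tau(\Phi)-S_\tau(\Psi)|\le C\|R_m\Phi-\Psi\|_1+Cue^{-m}.
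\end{equation}
Indeed, apply Lemma \ref{inv} to $F={\bf 1}_\cC e^{i\tau D}\Phi$. We have $P_mF={\bf 1}_\cC e^{i\tau D}\tilde\Phi$, where $\tilde\Phi$ is the part of the sum $R_m\Phi$ taken over $G_m$. The function $\tilde\Phi$ has Lipschitz constant $O(e^{4Am})$, and $\|\tilde\Phi-R_m\Phi\|_1\le Cue^{-m}$. Now apply Lemma \ref{sample} to $\tilde\Phi-\Psi$.

We shall use (\ref{block}) for functions concentrated within $U^{0.55}$ of a level $u\in[U^{0.6},U]$. Outside that interval, they and their derivatives will be $O(U^{-10}(1+|h-u|)^{-2})$. A smooth cutoff then costs $O(U^{-9})$, both in $S_\tau$ and in $L^1$, and we suppress it.

{\it Step 2: large $\tau$.} Take $u=U$, $m=\lfloor\eps U\rfloor$ and $\Psi=0$. By (\ref{fourier}) and Proposition \ref{spec}, for each $x$ and $h$ the $L^2(d\xi)$ norm of $R_m\Phi_U$ is $O(e^{-cm\tau^2})$. By (\ref{chern}), the range $|h|>2U$ makes a negligible contribution to its $L^1$ norm. So (\ref{block}) gives $S_\tau(\Phi_U)=O(Ue^{-cU\tau^2}+U^{-9})$. This proves the second estimate.

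{\it Step 3: descent.} Put $u_n=U-bn$, and let $(Y_n,Z_n)$ be a centered Gaussian vector whose covariance form is $nq$. Define
\begin{equation}\label{profile}
\zeta_n(h)=\int\hat\zeta(t)e^{it(h-u_n)-nq(t,\tau)/2}dt=\E\bigl[e^{i\tau Z_n}\zeta(h-u_n+Y_n)\bigr].
\end{equation}
For $n=O(U)$, the second formula shows that $\zeta_n$ is concentrated near $u_n$ as required in Step 1. It also shows that $\|\zeta_n\|_1$ and $M(|\zeta_n|)$ are bounded.

Suppose that $u_n\ge U^{0.6}$ and $\eps u_n/3\le m\le\eps u_n$. On bounded sets of real $\theta$, Proposition \ref{spec} gives
$$\bigl\|Q_\theta^m\chi-e^{m(ibt-q(\theta)/2)}\Pi\chi\bigr\|_\cB\le C|\theta|e^{-cm|\theta|^2}+Ce^{-cm}.$$
The integral of the right side over $t$ in the support of $\hat\zeta$ is $O(1/m)$. So by (\ref{fourier}), the function $R_m(\chi\zeta_n)-(\Pi\chi)\zeta_{n+m}$ has $L^2(d\xi)$ norm $O(1/m)$ for each $x$ and $h$. By (\ref{chern}), its $L^1$ norm on the set $|h-u_{n+m}|>3U^{0.55}$ is $O(U^{-9})$. Hence (\ref{block}) yields
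$$S_\tau(\chi\zeta_n)=(\Pi\chi)\,S_\tau(\zeta_{n+m})+O(U^{0.55}/m).$$

Apply this repeatedly, with $\chi=1$ after the first time, along levels that form an approximately geometric progression. Any level $u_n\in[U^{0.6},3U/4]$ can be reached in this way, and the errors form a geometric series. For all such $n$,
\begin{equation}\label{descent}
S_\tau(\Phi_U)=(\Pi\chi)\,S_\tau(\zeta_n)+O(U^{-0.05}).
\end{equation}

{\it Step 4: the case $\tau=0$.} Put $W(U)=S_0(\zeta(h-U))$. This is a bounded function. By (\ref{profile}) and (\ref{descent}),
\begin{equation}\label{heat}
W(U)=\E\,W(u_n-Y_n)+O(U^{-0.05}).
\end{equation}
Let $|\tilde U-U|\le U^{0.6}$, and descend from both $U$ and $\tilde U$ to a level within $O(1)$ of $U/2$. The two Gaussian laws in (\ref{heat}) have means differing by $O(1)$ and variances with ratio $1+O(U^{-0.4})$. Hence $W(\tilde U)=W(U)+O(U^{-0.05})$.

Since $Y_n$ has size about $\sqrt U$, we can use this near the level $u_n$ to remove $Y_n$ from (\ref{heat}). We get $W(U)=W(u)+O(U^{-0.05})$ for all $u\in[U/2,3U/4]$, and therefore for all $u\in[U/2,U]$. Summing over dyadic scales shows that $W$ has a limit, approached at the rate $O(U^{-0.05})$.

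The limit is linear in $\zeta$. If $\int\zeta=0$, then $\zeta$ is the derivative of a band-limited function, and integration by parts in (\ref{heat}) shows that the limit is zero. So, for some $c_\cC\ge0$,
\begin{equation}\label{limit}
W(U)=c_\cC\int\zeta+O(U^{-0.05}).
\end{equation}

{\it Step 5: small $\tau$.} Let $|\tau|\le U^{-1/2}\log U$, and choose $n$ with $u_n=U^{0.6}+O(1)$ in (\ref{descent}). By (\ref{tail}), the slopes with $h\le2U^{0.6}$ and $|D|>U^{0.42}$ have total weight $O(U^{-10})$. So we may replace $e^{i\tau D}$ by 1 in $S_\tau(\zeta_n)$, with an error $O(U^{-0.08}\log U)$. By (\ref{profile}) and (\ref{limit}), what remains is
$$\E\bigl[e^{i\tau Z_n}W(u_n-Y_n)\bigr]=c_\cC\Bigl(\int\zeta\Bigr)e^{-nq(0,\tau)/2}+O(U^{-0.03}).$$
Finally, $nq(0,\tau)=\sigma^2\tau^2U+O(U^{-0.4}\log^2U)$.
\proofend

\subsection{Further proofs}

Let $\psi$ be band-limited. Multiply the estimates of Proposition \ref{char} by $\sqrt U\hat\psi(\tau)e^{-i\tau s}$ and integrate over $\tau$. The errors contribute $O(U^{-0.03}\log U)$. We conclude that, uniformly in $s$,
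\begin{equation}\label{master}
\sqrt U\sum_{x\in\cC}M(x)\,\Xi(x,x',h-U,D-s)=\frac{c_\cC\,e^{-s^2/(2\sigma^2U)}}{\sigma\sqrt{2\pi}}\int\Xi+o(1)
\end{equation}
for the test function $\Xi=\chi\zeta\psi$ on $S\times S\times\R^2$. The case $\tau=0$ gives, for $\Phi=\chi\zeta$,
\begin{equation}\label{equi}
\sum_{x\in\cC}M(x)\,\Phi(x,x',h-U)\to c_\cC\int\Phi.
\end{equation}

Band-limited functions can be chosen nonnegative and positive on a given interval, and their class is stable under multiplication by characters. By L\'evy's continuity theorem, applied along sequences for which $s/\sqrt U$ has a finite or infinite limit, (\ref{master}) extends to all bounded, compactly supported, almost everywhere continuous test functions. The same holds for (\ref{equi}).

\paragraph{Proof of Theorems \ref{llt} and \ref{types}.}
Let $U=\log T$. There are continuous functions $\chi_1,\chi_2$ on $S\times S$ such that
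$$\log H=h+\chi_1,\qquad \log L-\kappa U=D+\kappa(h-U)+\chi_2.$$
Counting slopes and dividing by $T^2$ amounts to using the weight $M(x)e^{2(h-U)}$. So we apply (\ref{equi}) and (\ref{master}) to the functions
$$\Phi(x,\xi,y)=e^{2y}\,{\bf 1}\{y+\chi_1\le0\},\qquad \Xi(x,\xi,y,r)=\Phi\cdot{\bf 1}\{r+\kappa y+\chi_2\in I\}.$$

Their supports are unbounded as $y\to-\infty$, but this causes no difficulty. For $j\le U/2$, the range $y\in[-j-1,-j]$ contributes $O(e^{-2j})$, by the same two formulas at the level $U-j$. The range $y<-U/2$ contains only $O(T)$ slopes.

Since $\int\Xi=|I|\int\Phi$, we find that the number of $x\in\cC$ with $H\le T$ is $(c_\cC\int\Phi+o(1))T^2$. The number that also satisfy $\log L-\kappa U\in s+I$ is
$$\frac{T^2}{\sqrt U}\Bigl(c_\cC\int\Phi\cdot\frac{|I|}{\sigma\sqrt{2\pi}}\,e^{-s^2/(2\sigma^2U)}+o(1)\Bigr).$$
The sum of the $c_\cC$ over the finitely many orbits of $\Gamma$ is positive, by Schanuel's count. An orbit of a larger subgroup is a finite union of orbits of $\Gamma$. This proves Theorem \ref{types}(i), (ii) and the local formula in Theorem \ref{llt}. Summing that formula over unit intervals gives the convergence in distribution. In particular, $\sigma$ does not depend on the choice of $\Gamma$ or $\nu$.

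By (\ref{equi}), the points $(x,x',h-U)$ with $x\in\cC$, each given mass $T^{-2}$, converge vaguely to $c_\cC e^{2y}dx\,d\xi\,dy$. An element $g\in GL(2,\cO)$ acts on these points by
$$(x,\xi,y)\mapsto(gx,\ g'\xi,\ y+\log|gv|+\log|g'w|).$$
This map preserves $e^{2y}dx\,d\xi\,dy$, because $|\det g\cdot\det g'|=1$. Hence an orbit and its image have the same constant, which proves Theorem \ref{types}(iii).
\proofend

\paragraph{Proof of Corollary \ref{dod}.}
Choose a normal subgroup of finite index in $G_5$ that lies inside the given subgroup. The group $G_5\subset PSL(2,\cO)$ is transitive on $\PP^1(K)$, so it permutes the orbits of this normal subgroup transitively. By Theorem \ref{types}(iii), they all have the same density. A cusp of relative width $k$ consists of the fraction $k/n$ of them.
\proofend

\section{Expected further results}

The proof gives no closed formula for $\sigma$. It also says nothing about thin families of slopes, such as the multiples $ns$, which are too sparse for Lemma \ref{sample}.

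For $s$ proportional to $\log T$, Theorem \ref{dev} gives the bound $\exp(-c\sqrt{\log T})$, which is weaker than a power of $T$. We expect this to be the true order. A slope of height $e^h$ whose length has logarithm of order $h^2$ should pass its excess length on to a fraction of about $e^{-2h}$ of all higher slopes.

The regular heptagon has a cubic trace field, and its periodic slopes form a proper subset of $\PP^1(K)$ whose description is an open problem; see \cite{Wi}. The present paper does not address that problem. Lemma \ref{walk}(ii) holds for each of the two Galois conjugates separately, but our method would need such an identity for both at once. The two exponents are $3/5$ and $1/5$. We conjecture that a typical periodic slope of height $H$ has length $H^{5+o(1)}$, again with log-normal fluctuations.

\end{document}
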